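\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CalL}{\mathcal{L}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\Span}{\operatorname{span}}
\newcommand{\Hom}{\operatorname{Hom}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title[Local systems on hyperplane complements]
{The number of variables of an irreducible local system on a hyperplane complement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the number of variables on which an irreducible local system on the complement of a complex hyperplane arrangement can essentially depend. If the local system has rank $N$, the hyperplanes with non-scalar monodromy form an arrangement of rank at most $2N+O(\log N)$, over any algebraically closed coefficient field. For a complex local system without logarithmic monodromy (for instance a unitary one), and for $N$ prime or $N\geq144$, the bound improves to $N+3$. For real arrangements it improves further to $N+2$, which is attained. The proofs combine a Lefschetz theorem for local subgroups of the fundamental group with theorems of Sylvester--Gallai type.
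\end{abstract}
\maketitle

\section{Introduction}
Let $E$ be a finite set of nonzero, pairwise non-proportional linear forms on $\C^n$, and let
\[ M(E):=\{z\in\C^n\,|\,f(z)\neq0,\ \forall f\in E\}. \]
For $F\subseteq E$ write $\rk F$ for the dimension of the span of $F$. We call $E$ \textbf{real} if its members have real coefficients.

Rank-one local systems on $M(E)$ exist with any prescribed monodromy around the hyperplanes. Those of higher rank are much scarcer. Given a local system $\CalL$, call $f\in E$ \textbf{active} if the monodromy around $f=0$ is not a scalar, and define
\[ a(\CalL):=\rk\{f\in E\,|\,f\text{ is active}\}. \]
After tensoring with a rank-one local system, $\CalL$ is the pull-back of a local system on a hyperplane complement in $\C^{a(\CalL)}$ by a linear map (see Lemma \ref{twistlemma}). So $a(\CalL)$ is the number of variables on which $\CalL$ essentially depends. The classical example is Lauricella's hypergeometric system of rank $N$, which lives on the braid arrangement of rank $N+1$ (see \cite{dm}). The problem we address is how large $a(\CalL)$ can be for an irreducible local system of rank $N$, when the arrangement is arbitrary.

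Two special cases have answers. For local systems on the braid arrangement which descend to the quotient by the symmetric group, there is Formanek's theorem \cite{formanek}: an irreducible complex representation of the braid group on $n$ strands has dimension $1$ or at least $n-2$. Larsen and Rowell \cite{lr} go further for unitary representations. These arguments use the braid relations and the conjugacy of the generators, and neither is available for a general arrangement. At the other extreme are local systems pulled back from a punctured line by a pencil, to which the following result applies.

\begin{theorem}\label{pythm}
\textup{(Pereira--Yuzvinsky, \cite{py}.)} If a pencil of hypersurfaces with irreducible general member has at least three members which are unions of hyperplanes, then these hyperplanes form an arrangement of rank at most $5$.
\end{theorem}

\noindent
Many local systems of low rank do come from curves (see Corlette and Simpson \cite{cs} for rank two), but such factorization theorems leave out the rigid and the finite ones. We know of no earlier bound for $a(\CalL)$ which holds for all arrangements, even when $N=2$.

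Our first result (Theorem \ref{generalthm}) is that every irreducible local system of rank $N$, over an algebraically closed field of any characteristic, satisfies
\begin{equation}\label{introgeneral}
a(\CalL)\leq 2N-1+5\,\Omega(N),
\end{equation}
where $\Omega(N)\leq\log_2N$ is the number of prime factors of $N$, counted with multiplicity. Lauricella's system shows that linear growth is correct.

The main result determines the maximum much more precisely. Say that a complex local system is \textbf{logarithm-free} if the full rotation about each intersection of hyperplanes acts by a diagonalizable matrix (Definition \ref{logdef}). This holds for all unitary local systems, and so for all those with finite monodromy. We prove in Theorem \ref{sharpthm} that if $\CalL$ is irreducible and logarithm-free, and $N$ is prime or $N\geq144$, then
\begin{equation}\label{introsharp}
a(\CalL)\leq N+3,\qquad\text{and}\qquad a(\CalL)\leq N+2\ \text{ if $E$ is real.}
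\end{equation}
The value $N+2$ is attained for every $N\geq2$, by a unitary local system on the reflection arrangement of type $D_{N+2}$ (Example \ref{sharpex}). Some restriction on $N$ is necessary (Example \ref{tensorex}). For these $N$, then, the logarithm-free problem is solved exactly for real arrangements, and to within $1$ in general. When logarithms are allowed, \eqref{introgeneral} falls short of the examples by a factor of about $2$.

The same method bounds the rank of the non-central ramification of a Galois covering with finite group $G$ by $\frac72\log_2|G|$ (Corollary \ref{finitecor}). It also extends the bound of Theorem \ref{pythm} to all rank-two local systems with non-abelian monodromy (Corollary \ref{twocor}).

The proofs have two halves. First we find a flat $F$ of small rank such that $\CalL$ is already irreducible near the corresponding subspace. This is done one step at a time, because the fundamental group is generated by the local subgroups at the flats covering any given flat. Then we bound the corank of $F$. If it is large, the configuration of forms modulo $F$ contains an independent flat. Near this flat the complement is generically a fibre product of families of punctured lines. The fibres give commuting normal subgroups, and an irreducible representation has room for only a few of these.

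Section 4 contains the representation theory, and Section 3 the two facts about fundamental groups on which it rests. The independent flats are supplied by the purely combinatorial Section 2.

\section{Independent flats of complex vector configurations}
Let $E$ be a finite set of nonzero, pairwise non-proportional vectors in a complex vector space.

\begin{definition}
A subset $F\subseteq E$ is a \textbf{flat} if $F=E\cap\Span F$. It is an \textbf{independent flat} if moreover $|F|=\rk F$. A flat $Y$ \textbf{covers} the flat $F$ if $Y\supset F$ and $\rk Y=\rk F+1$.
\end{definition}

\begin{theorem}\label{kellythm}
\textup{(Kelly \cite{kelly}; Sylvester--Gallai in the real case.)} If $\rk E\geq4$, or if $E$ is real and $\rk E\geq3$, then $E$ has an independent flat of rank $2$.
\end{theorem}

We also need independent flats whose rank is proportional to $\rk E$. In the real case they are provided by Hansen's theorem \cite{hansen}. We give a proof in the complex case. It is a weighted form of the second-moment argument of de Borbon and Panov \cite{bp} and of Kroeker and Lund \cite{kl}, which is close to the design matrix method of \cite{dsw}. The analytic input is the following.

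\begin{theorem}\label{barthethm}
\textup{(Barthe \cite{barthe}, see \cite[Lemma 2.1]{kl}.)} Let $(v_i)$ be a finite family of nonzero vectors spanning a complex vector space $W$, and let $\theta>0$. Suppose that each subspace $W'$ contains at most $\theta^{-1}\dim W'$ members of the family. Then for any $\epsilon>0$ there is a Hermitian inner product on $W$ such that the vectors $u_i=v_i/\|v_i\|$ satisfy $\theta\sum_i|\langle u_i,u\rangle|^2\leq1+\epsilon$ for all unit vectors $u$.
\end{theorem}

Since we will pass to quotient spaces, we work with an arbitrary finite family $(v_i)_{i\in I}$, in which zero and proportional members are allowed. The weights below are those of the principal partition of a matroid (see \cite{fujishige}).

\begin{definition}
For $\theta\geq0$, the function $\phi_\theta(J):=\rk J-\theta|J|$ on subsets of $I$ is submodular, so it has a unique largest minimizer $I_\theta$. The \textbf{weight} of $i\in I$ is $y_i:=\inf\{\theta\,|\,i\in I_\theta\}$. We write $y(J)=\sum_{i\in J}y_i$.
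\end{definition}

\begin{lemma}\label{weightlemma}
\begin{enumerate}
\item We have $I_\theta=\{i\,|\,y_i\leq\theta\}$, and this set contains every $i$ for which $v_i$ lies in its span. In particular $y_i=0$ if and only if $v_i=0$.
\item Let $\theta>0$ be a weight, and let $W_\theta$ be the span of the vectors of weight $\leq\theta$ modulo the span of those of weight $<\theta$. The images in $W_\theta$ of the vectors of weight $\theta$ satisfy the hypotheses of Theorem \ref{barthethm}.
\item $y(I)=\rk I$.
\item If $v_j\neq0$ and $y_i'$ are the weights of the family reduced modulo $v_j$, then $y'(J)\geq y(J)-1$ for all $J\subseteq I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\phi,\phi'$ be submodular functions with largest minimizers $J,J'$, and suppose that $\phi'-\phi$ is non-increasing with respect to inclusion. Then
\[ \phi'(J\cup J')-\phi'(J')\leq\phi(J\cup J')-\phi(J')\leq\phi(J)-\phi(J\cap J')\leq0, \]
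so $J\subseteq J'$. Thus $I_\theta$ increases with $\theta$. Clearly $I_0$ indexes the zero vectors and $I_1=I$. For $\theta'$ close enough to $\theta$, the set $I_{\theta'}$ minimizes $\phi_\theta$ by continuity, so it lies in $I_\theta$. Adjoining a vector in the span of a set does not increase $\phi_\theta$. This proves (1).

For $\theta>0$, it also shows that $I_{<\theta}:=\{i\,|\,y_i<\theta\}$ minimizes $\phi_\theta$ and is closed under taking spans. Hence for $J\subseteq I_\theta\setminus I_{<\theta}$,
\[ \theta|J|\leq\rk(J\cup I_{<\theta})-\rk I_{<\theta}, \]
with equality for $J=I_\theta\setminus I_{<\theta}$. The inequality gives (2), and summing the equalities gives (3).

Reduction modulo $v_j$ lowers $\rk J$ by $1$ if $v_j$ is in the span of $J$, and otherwise leaves it unchanged. So the comparison above gives $y_i'\leq y_i$ for all $i$. By (3) the differences add up to $1$, whence (4).
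\end{proof}

Call $i\in I$ \textbf{simple} if $v_i\neq0$ and no other nonzero member of the family is proportional to $v_i$. Let $S$ be the set of simple indices. For $j\in S$, let $R(j)$ consist of $j$ and those $i\in S\setminus\{j\}$ for which $\Span\{v_i,v_j\}$ contains a third nonzero member. The indices in $S\setminus R(j)$ remain simple after reduction modulo $v_j$.

\begin{lemma}\label{selectlemma}
If $S\neq\emptyset$, there is some $j\in S$ with $y(R(j))\leq4$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{barthethm} in each $W_\theta$. Put $s_{ij}=|\langle u_i,u_j\rangle|^2$ if $y_i=y_j>0$, and $s_{ij}=0$ otherwise. Then
\begin{equation}\label{frameeqn}
\sum_{i\neq j}y_is_{ij}\leq1+\epsilon-y_j\quad\text{ for all }j\in S.
\end{equation}
Let $L$ index the nonzero members lying in some two-dimensional subspace, and suppose that $m:=|L\cap S|\geq2$ and $|L|\geq3$. We claim that
\begin{equation}\label{lineeqn}
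\sum_{j\in L\cap S}\ \sum_{i\in(L\cap S)\setminus\{j\}}y_iy_j\ \leq\ 4\sum_{j\in L\cap S}\ \sum_{i\in L\setminus\{j\}}y_iy_js_{ij}.
\end{equation}
Let $\theta$ be the largest weight occurring in $L$. The left-hand side is at most $m(m-1)\theta^2$.

Suppose first that all of $L$ has weight $\theta$. For $p$ unit vectors in a space of dimension at most $2$, the sum of $s_{ij}$ over ordered pairs $i\neq j$ is at least $p^2/2-p$, by the Cauchy--Schwarz inequality for the eigenvalues of their Gram matrix. If $m\geq3$, this proves the claim, since $4(m^2/2-m)\geq m(m-1)$. If $L\cap S=\{i,j\}$, then $L$ contains an index $h$ which is not simple, along with a second index in the same direction. So the right-hand side is at least $8\theta^2(s_{ij}+s_{ih}+s_{jh})\geq6\theta^2$.

Suppose next that some member of $L$ has weight $<\theta$. By (1) of Lemma \ref{weightlemma}, all such members are proportional. There are at least three directions in $L$, so the number $p$ of members of weight $\theta$ is at least $2$. These are all proportional in $W_\theta$, so $s_{ij}=1$ for any two of them. If $m'$ of them are simple, then $m-1\leq m'\leq p$, and the right-hand side equals
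\[ 4m'(p-1)\theta^2\geq m'(p+1)\theta^2\geq m(m-1)\theta^2. \]
This proves \eqref{lineeqn}.

A pair $(i,j)$ with $j\in S$ and $i\neq j$ lies in at most one $L$. Summing \eqref{lineeqn} over $L$, using \eqref{frameeqn}, and letting $\epsilon\to0$, we obtain
\[ \sum_{j\in S}y_j\bigl(y(R(j))-y_j\bigr)\leq4\sum_{j\in S}y_j(1-y_j). \]
So the average of $y(R(j))$, weighted by $y_j$, is at most $4$.
\end{proof}

\begin{proposition}\label{flatprop}
The set $E$ has an independent flat of rank at least $\frac15\rk E$.
\end{proposition}

\begin{proof}
Initially every member is simple, so $y(S)=\rk E$. As long as $S\neq\emptyset$, choose $j$ as in Lemma \ref{selectlemma} and reduce the family modulo $v_j$. By (4) of Lemma \ref{weightlemma}, each step lowers $y(S)$ by at most $5$, so there are at least $\frac15\rk E$ steps. As $j$ is simple, each step sends exactly one new member to zero. Hence the chosen vectors form an independent flat.
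\end{proof}

\section{Local subgroups of the fundamental group of $M(E)$}
Now let $E$ be a set of linear forms as in the introduction, and write $M=M(E)$ and $\Gamma=\pi_1(M)$. A \textbf{meridian} of $f\in E$ is an element of $\Gamma$ which is freely homotopic to a small positive loop around a general point of the hyperplane $f=0$.

\begin{lemma}\label{twistlemma}
Let $\rho:\Gamma\to G$ be a homomorphism, $Z$ a central subgroup of $G$, and $E'$ the set of $f\in E$ whose meridians are not mapped into $Z$. There is a homomorphism $\chi:\Gamma\to Z$ such that the pointwise product $\chi\rho$ factors through $\pi_1(M(E'))$.
\end{lemma}

\begin{proof}
The meridians give a basis of $H_1(M,\Z)$. So we can choose $\chi$ such that $\chi\rho$ kills the meridians of $E\setminus E'$, and these generate the kernel of the surjection $\Gamma\to\pi_1(M(E'))$.
\end{proof}

For a flat $F$, let $X_F$ be the subspace on which all members of $F$ vanish, and let $X_F^\circ$ be the dense, connected open subset of $X_F$ on which no other member of $E$ vanishes.

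\begin{definition}
A \textbf{chart} at $F$ is a convex open subset $C\subseteq\C^n$ which meets $X_F$, and on which no member of $E\setminus F$ has a zero. A \textbf{local subgroup} at $F$ is the image $\Gamma_F$ of $\pi_1(C\cap M)$ in $\Gamma$, for some chart $C$ at $F$ and some path joining the base-points.
\end{definition}

Scaling towards a point of $C\cap X_F$ shows that $C\cap M\hookrightarrow M(F)$ is a homotopy equivalence. Since $X_F^\circ$ is connected, the resulting homomorphism $\pi_1(M(F))\to\Gamma$ is well defined up to conjugacy. So the local subgroups at $F$ form one conjugacy class, and a local system $\CalL$ on $M$ determines a local system $\CalL_F$ on $M(F)$. If $F\subseteq Y$, every chart at $Y$ contains a chart at $F$. Hence $\Gamma_Y$ contains a local subgroup at $F$, and $(\CalL_Y)_F\cong\CalL_F$. Note that $\Gamma_\emptyset=1$, $\Gamma_E=\Gamma$, and $\Gamma_{\{f\}}$ is generated by a meridian.

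Our first tool is a Lefschetz theorem for a neighbourhood of a special line, in the spirit of \cite{nori}. We deduce it from Zariski's theorem that $\pi_1(\lambda\cap M)\to\Gamma$ is surjective for all affine lines $\lambda$ in a dense Zariski-open set.

\begin{proposition}\label{genprop}
Let $F\neq E$ be a flat and $\Gamma_F$ a local subgroup at $F$. There are local subgroups $\Gamma_Y\supseteq\Gamma_F$, one for each flat $Y$ covering $F$, which together generate $\Gamma$.
\end{proposition}

\begin{proof}
By conjugacy it suffices to treat one local subgroup at $F$. Choose $x,w\in X_F^\circ$. For $f\notin F$, the function $f(x+sw)$ has a single zero, which is nonzero and depends only on the cover $Y$ of $F$ containing $f$. Call it $s_Y$. Different covers give non-proportional forms on $X_F$, so we may choose $x,w$ such that the numbers $s_Y$ have distinct arguments.

For small $\eta$, the $\eta$-neighbourhood $C_Y$ of the segment $[x,x+s_Yw]$ is a chart at $Y$. It contains the $\eta$-ball $C$ about $x$, which is a chart at $F$. Taking the base-point in $C\cap M$, we obtain local subgroups $\Gamma_Y\supseteq\Gamma_F$. The sets $C_Y\cap C_{Y'}\cap M$ are connected. So by van Kampen's theorem, the $\Gamma_Y$ generate the image of $\pi_1(\bigcup_YC_Y\cap M)$.

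It remains to see that this image is $\Gamma$. Let $D\subset\C$ be a small star-shaped open neighbourhood of $\bigcup_Y[0,s_Y]$. Consider the pairs $(x',w')\in\C^n\times M$ such that
\[ x'+\overline{D}w'\subset\bigcup_YC_Y,\qquad -f(x')/f(w')\in D\ \text{ for all }f\in E. \]
They form an open set, which contains $(x,w')$ for every $w'\in M$ close to $w$. So one of these pairs defines a line $\lambda=x'+\C w'$ to which Zariski's theorem applies. The disc $x'+Dw'$ contains all the punctures of $\lambda\cap M$, so loops in it generate $\pi_1(\lambda\cap M)$. The result follows.
\end{proof}

\begin{definition}
A flat $Y\supseteq F$ is \textbf{split over $F$, of width $t$}, if $\rk Y=\rk F+t$ and $Y$ contains exactly $t$ flats covering $F$.
\end{definition}

Choosing one form from each cover of $F$, and reducing modulo $\Span F$, gives a set of nonzero, pairwise non-proportional vectors of rank $\rk E-\rk F$. Its independent flats correspond to the flats split over $F$. So Theorem \ref{kellythm} and Proposition \ref{flatprop} have the following translation.

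\begin{lemma}\label{splitlemma}
Let $F$ be a flat and $c=\rk E-\rk F$. There is a flat split over $F$ of width at least $c/5$. If $c\geq4$, or if $E$ is real and $c\geq3$, there is one of width $2$.
\end{lemma}

\begin{proposition}\label{productprop}
Let $Y$ be split over $F$, of width $t$. Then $\Gamma_Y$ has pairwise commuting normal subgroups $K_1,\cdots,K_t$, and each $K_s$ contains a meridian $\gamma_s$ such that $\Gamma_Y$ is the product of $K_s$ and the centralizer of $\gamma_s$. In particular, in any quotient of $\Gamma_Y$ in which $K_s$ becomes abelian, $\gamma_s$ becomes central.
\end{proposition}

\begin{proof}
We can choose coordinates $(z,x_1,\cdots,x_t)$ on $\C^n$ such that the members of $F$ depend only on $z$, and the other members of $Y$ are, up to scalars, the forms
\[ x_s-\alpha(z),\qquad 1\leq s\leq t,\ \alpha\in A_s, \]
for some nonempty finite sets $A_s\subset\Span F$. Let $M'\subseteq M(Y)$ be the set where, for each $s$, the numbers $\alpha(z)$ with $\alpha\in A_s$ are distinct. It is Zariski-open and dense, so $\pi_1(M')$ surjects onto $\Gamma_Y$.

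Forgetting $x_s$ defines a fibre bundle $M'\to M_s'$ whose fibre is a punctured line. Let $K_s$ be the image of the fundamental group of this fibre. It is normal by the homotopy exact sequence. The fibre of $M'$ over a fixed $z$ is the product of these $t$ punctured lines, so the subgroups $K_s$ commute with each other.

Finally, fix $\alpha\in A_s$ and a small enough positive continuous function $\epsilon$ on $M_s'$. The formula $x_s=\alpha(z)+\epsilon e^{i\theta}$ defines a map $M_s'\times S^1\to M'$ over $M_s'$. The circle gives a meridian $\gamma_s\in K_s$, and the other factor gives a subgroup which centralizes it and surjects onto $\pi_1(M_s')$.
\end{proof}

The way these propositions work together is easiest to see for finite groups.

\begin{corollary}\label{finitecor}
Let $\Gamma\to G$ be a surjection onto a finite group. The set of $f\in E$ whose meridians have non-central image has rank at most $\frac72\log_2|G|$.
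\end{corollary}

\begin{proof}
Apply Lemma \ref{twistlemma} with $Z$ the centre of $G$. This replaces $G$ by a subgroup $G'$ with $G'Z=G$, whose centre is $G'\cap Z$. So we may assume that no meridian has central image.

If $\Gamma_F$ does not surject onto $G$, Proposition \ref{genprop} gives a cover of $F$ with a strictly larger image. Hence some flat $F$ of rank at most $\log_2|G|$ has image $G$. If $Y$ is split over $F$ of width $t$, the images of $K_1,\cdots,K_t$ in $G$ are non-abelian. Their product surjects onto the direct product of their inner automorphism groups, each of which has order at least $4$. So $t\leq\frac12\log_2|G|$, and Lemma \ref{splitlemma} finishes the proof.
\end{proof}

\begin{corollary}\label{twocor}
If $\CalL$ is a local system of rank $2$ with non-abelian monodromy, over any field, then $a(\CalL)\leq5$. If $E$ is real, then $a(\CalL)\leq4$.
\end{corollary}

\begin{proof}
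By Lemma \ref{twistlemma} we may assume that all forms are active. The centralizer of a non-scalar $2\times2$ matrix is abelian. So by Proposition \ref{genprop}, applied to a flat of rank $1$, some flat $F$ of rank $2$ has non-abelian local monodromy.

Suppose that $Y$ is split over $F$ of width $2$. The image of $K_2$ centralizes that of $\gamma_1$, so it is abelian. Hence the image of $\gamma_2$ is central in that of $\Gamma_Y$, which is therefore abelian. This is a contradiction, so Lemma \ref{splitlemma} gives the result.
\end{proof}

\section{Irreducible local systems on $M(E)$}
Let $\CalL$ be an irreducible local system of rank $N\geq2$ on $M$, over an algebraically closed field. Let $V$ be its fibre, $G\subseteq GL(V)$ its monodromy group, and $G_F$ the image of $\Gamma_F$. Call a flat $F$ \textbf{full} if $V$ is irreducible under $G_F$. Any flat containing a full flat is full.

We first find full flats of small rank. For later use we allow an auxiliary subgroup $T\subseteq GL(V)$ normalized by $G$; the main case is $T=1$. Let $\ell_T(F)$ be the length of $V$ as a module over $TG_F$. It does not depend on the choice of $\Gamma_F$. We omit the subscript when $T=1$.

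\begin{proposition}\label{growthprop}
Every flat $F$ is contained in a flat $F'$ with $\ell_T(F')=1$ and
\[ \rk F'-\rk F\leq2\ell_T(F)-1. \]
If $V$ is semisimple over $TG_Y$ for all flats $Y$, the bound can be replaced by $\ell_T(F)$.
\end{proposition}

\begin{proof}
Write $\rad_F$ for the radical of the $TG_F$-module $V$, write $\tau(F)$ for the length of $V/\rad_F$, and put $\Phi(F)=\ell_T(F)+\tau(F)$. Call $F$ \textbf{isotypic} if this module is a direct sum of $m\geq2$ isomorphic simple modules.

Let $Y$ cover $F$, with $G_Y\supseteq G_F$. Clearly $\ell_T(Y)\leq\ell_T(F)$. Also $\tau(Y)\leq\tau(F)$, because each simple summand of $V/\rad_Y$ has a simple quotient over $TG_F$. Suppose that $\Phi(Y)=\Phi(F)$. Then all composition factors over $TG_Y$ stay simple over $TG_F$, so $\rad_F\subseteq\rad_Y$, and comparing lengths gives $\rad_F=\rad_Y$.

Now assume $\ell_T(F)>1$, so that $F\neq E$. Choose a proper nonzero $TG_F$-submodule $U$ as follows:
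\begin{itemize}
\item $U=\rad_F$, if $V$ is not semisimple;
\item an isotypic component, if $V$ is semisimple and $F$ is not isotypic;
\item any simple submodule, if $F$ is isotypic.
\end{itemize}
Since $G$ is irreducible, Proposition \ref{genprop} gives a cover $Y$ with $G_Y\supseteq G_F$ such that $G_Y$ does not preserve $U$.

In the first case $\Phi(Y)<\Phi(F)$, by what we just saw. The same holds in the second case, since otherwise $V$ would be a direct sum of simple $TG_Y$-modules which stay simple over $TG_F$, and $U$ would be the sum of some of them. In the third case, either $\Phi(Y)<\Phi(F)$ or $Y$ is not isotypic. For otherwise $V\cong U_0\otimes W$, with both groups acting trivially on $W$ and irreducibly on $U_0$, and they would have the same submodules.

If $Y$ is isotypic with multiplicity $m$, both $\Phi(Y)$ and $\Phi(F)$ are multiples of $m$, so a nonzero difference is at least $2$. Let $\iota(F)$ be $1$ if $F$ is isotypic and $0$ otherwise. We have shown that the step from $F$ to $Y$ strictly lowers $\Phi+\iota$. This quantity starts at no more than $2\ell_T(F)+1$, and is always at least $2$. That gives the first bound.

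In the semisimple case $\Phi=2\ell_T$, and the same reasoning shows that $\ell_T+\iota$ strictly decreases. That gives the second.
\end{proof}

\begin{proposition}\label{cliffordprop}
Assume that all forms are active. Let $F$ be full, and let $Y$ be split over $F$, of width $t$. Then $t\leq\Omega(N)$. If $t\geq2$, one of the following holds:
\begin{enumerate}
\item $V$ is a direct sum of $b$ subspaces permuted transitively by $G_F$, where $2\leq b\leq N/4$; or
\item $V=V_1\otimes V_2$ and $G_F\subseteq GL(V_1)\otimes GL(V_2)$, where both factors have dimension at least $2$.
\end{enumerate}
\end{proposition}

\begin{proof}
The group $\Gamma_Y$ acts irreducibly on $V$. Let $K_s$ and $\gamma_s$ be as in Proposition \ref{productprop}. By Clifford's theorem, $V$ is a direct sum of simple $K_s$-modules of a common dimension $n_s$. If $n_s=1$, the image of $K_s$ is abelian, so $\gamma_s$ acts by a scalar by Schur's lemma. This is excluded, so $n_s\geq2$.

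The simple constituents of $V$ under the normal subgroup $K_1\cdots K_t$ are tensor products, of dimension $n_1\cdots n_t$. Hence this number divides $N$, and $t\leq\Omega(N)$.

Suppose $t\geq2$, and let $b$ be the number of isotypic components of $V$ under $K_1$. Each is stable under $K_2$, so it has dimension at least $n_1n_2\geq4$. The irreducible group $G_F$ permutes them transitively. If $b\geq2$ we are in case (1). If $b=1$, the image of $K_1$ spans a matrix algebra of degree $n_1$ normalized by $G_F$, and we are in case (2).
\end{proof}

\begin{theorem}\label{generalthm}
We have $a(\CalL)\leq2N-1+5\,\Omega(N)$. If $N$ is prime, $a(\CalL)\leq2N+2$.
\end{theorem}

\begin{proof}
By Lemma \ref{twistlemma}, with $Z$ the group of scalars, we may assume that all forms are active. Proposition \ref{growthprop}, applied to the empty flat, gives a full flat of rank at most $2N-1$. By Proposition \ref{cliffordprop} and Lemma \ref{splitlemma}, its corank is at most $5\,\Omega(N)$, and at most $3$ if $N$ is prime.
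\end{proof}

From now on the coefficient field is $\C$.

\begin{definition}\label{logdef}
For a flat $F$, let $\zeta_F$ be the central element of $\pi_1(M(F))$ given by the loop $\theta\mapsto e^{i\theta}z$. We say that $\CalL$ is \textbf{logarithm-free} if $\zeta_F$ acts on the fibre of $\CalL_F$ by a diagonalizable matrix, for every flat $F$.
\end{definition}

\begin{proposition}\label{ssprop}
The irreducible local system $\CalL$ is logarithm-free if and only if all the local systems $\CalL_F$ are semisimple.
\end{proposition}

For unitary local systems both conditions are obvious. In general we use the following part of Kashiwara's conjecture, proved by Mochizuki \cite{mochizuki}. Let $s$ be a regular function on a smooth complex algebraic variety. For any semisimple perverse sheaf, the graded pieces of the monodromy filtration on its nearby cycles along $s$ are semisimple.

\begin{proof}
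The `if' direction is Schur's lemma. For the converse, write $\C^n=X_F\oplus W$, and consider the smooth variety of triples $(x,w,s)\in X_F\times W\times\C$ such that
\[ f(w)\neq0\ \text{ for }f\in F,\qquad f(x+sw)\neq0\ \text{ for }f\in E\setminus F. \]
The map $(x,w,s)\mapsto(x+sw,s)$ identifies the part $s\neq0$ with $M\times\C^\times$. Pull $\CalL$ back to this part and take the intermediate extension, which is simple.

Up to shift, its nearby cycles form a local system on the smooth divisor
\[ \{s=0\}=X_F^\circ\times(W\cap M(F)). \]
The restriction of this local system to the second factor is $\CalL_F$, and the monodromy in $s$ is $\zeta_F$. As $\zeta_F$ is diagonalizable, the monodromy filtration is trivial. So this local system is semisimple, and hence so is $\CalL_F$, by Clifford's theorem.
\end{proof}

The next lemma says that the two cases of Proposition \ref{cliffordprop} can only occur when a full flat is found well ahead of schedule.

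\begin{lemma}\label{shortlemma}
Let $\CalL$ be logarithm-free and $N\geq144$. If $G$ itself satisfies (1) or (2) of Proposition \ref{cliffordprop}, there is a full flat of rank at most $N/2+3\sqrt N$.
\end{lemma}

\begin{proof}
By Proposition \ref{ssprop}, every $G_F$ has reductive Zariski closure. So if $T$ is a reductive algebraic subgroup normalized by $G$, then $V$ is semisimple over every $TG_F$. We may therefore use the second bound of Proposition \ref{growthprop} throughout.

In case (1), Proposition \ref{genprop} lets us reduce the number of orbits on the set of $b$ subspaces by passing to a cover. So some flat $F_1$ of rank at most $b-1$ acts transitively. Let $T\cong(\C^\times)^b$ act by a scalar on each subspace. Every nonzero $TG_{F_1}$-submodule has dimension at least $b$, so $\ell_T(F_1)\leq N/b$. Raising the rank by at most $N/b$, we reach a flat $F_2$ with $\ell_T(F_2)=1$.

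If $U$ is a nonzero $G_{F_2}$-submodule, the sum of its $b$ projections is $V$, so $\dim U\geq N/b$. Hence $\ell(F_2)\leq b$. So there is a full flat of rank at most $2b-1+N/b$, and this is at most $N/2+3$ for $2\leq b\leq N/4$.

In case (2), let the dimensions of $V_1,V_2$ be $p\leq q$. Apply Proposition \ref{growthprop} to the empty flat, once with $T=1\otimes GL(V_2)$ and once with $T=GL(V_1)\otimes1$. Let $F_1$ be the smallest flat containing the two resulting flats. Then $\rk F_1\leq p+q$, and $G_{F_1}$ preserves no proper nonzero subspace of $V_1$ or of $V_2$. Identify $V$ with $\Hom(V_1^*,V_2)$. The images of the members of a nonzero $G_{F_1}$-submodule $U$ must span $V_2$, so $p\dim U\geq q$.

Suppose $q>p$. Then $\ell(F_1)\leq\min\{p^2,N/2\}$, so there is a full flat of rank at most
\[ p+N/p+\min\{p^2,N/2\}. \]
This function of $p$ is convex on $[2,\sqrt{N/2}]$ and decreasing on $[\sqrt{N/2},\sqrt N]$. So it is at most $N/2+\max\{6,3\sqrt{N/2}\}$.

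Suppose $q=p$. For a flat $F\supseteq F_1$, let $\Xi$ be the set of $G_F$-stable lines in $V$. Each is spanned by an invertible map $V_1^*\to V_2$. Distinct lines have distinct characters, since any two-dimensional space of maps contains a nonzero singular one. Hence $|\Xi|\leq N$. If $\varphi_1,\varphi_2,\varphi_3$ span stable lines, so does $\varphi_1\varphi_2^{-1}\varphi_3$. So $\Xi$ is either empty or a coset of a finite subgroup of $PGL(V_2)$.

If $\Xi\neq\emptyset$, Proposition \ref{genprop} gives a cover of $F$ for which $\Xi$ is replaced by a proper subset, necessarily of at most half the size. After at most $1+\log_2N$ such steps there are no stable lines, and then the length is at most $N/2$. So there is a full flat of rank at most
\[ 2\sqrt N+1+\log_2N+N/2\leq N/2+3\sqrt N. \qedhere \]
\end{proof}

\begin{theorem}\label{sharpthm}
Let $\CalL$ be an irreducible, logarithm-free complex local system of rank $N$ on $M(E)$.
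\begin{enumerate}
\item We have $a(\CalL)\leq N+5\,\Omega(N)$.
\item If $N$ is prime or $N\geq144$, then $a(\CalL)\leq N+3$.
\item If $N$ is as in (2) and $E$ is real, then $a(\CalL)\leq N+2$.
\end{enumerate}
\end{theorem}

\begin{proof}
Twisting by a rank-one local system does not affect the semisimplicity of the $\CalL_F$. Deleting hyperplanes with trivial monodromy does not change the local monodromy groups. So by Lemma \ref{twistlemma} and Proposition \ref{ssprop} we may assume that all forms are active.

Let $F$ be a full flat of minimal rank, and let $c=\rk E-\rk F$. Proposition \ref{growthprop} gives $\rk F\leq N$. Proposition \ref{cliffordprop} and Lemma \ref{splitlemma} give $c\leq5\,\Omega(N)$. This proves (1).

If no flat of width $2$ is split over $F$, then $c\leq3$, and $c\leq2$ in the real case, so (2) and (3) hold. This covers prime $N$.

Otherwise, let $N\geq144$. By Proposition \ref{cliffordprop} we can apply Lemma \ref{shortlemma} to the irreducible, logarithm-free local system $\CalL_F$ on $M(F)$. Minimality of $F$ gives $\rk F\leq N/2+3\sqrt N$, so
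\[ \rk E\leq N/2+3\sqrt N+5\log_2N\leq N. \]
The last inequality holds at $N=144$, and the difference of its two sides increases from there on.
\end{proof}

\begin{example}\label{sharpex}
Let $N\geq2$, $n=N+2$ and $\xi=e^{2\pi i/n}$. The largest eigenvalue of the adjacency matrix of a path with $n-1$ vertices is $2\cos(\pi/n)$, and it is simple. So there are unit vectors $e_1,\cdots,e_{n-1}$ spanning the Hermitian space $\C^N$ with
\[ \langle e_i,e_{i+1}\rangle=-\frac{1}{2\cos(\pi/n)},\qquad\langle e_i,e_j\rangle=0\ \text{ for }|i-j|\geq2. \]
Let $\sigma_i$ be the unitary reflection which multiplies $e_i$ by $-\xi$. Since $|1+\xi|=2\cos(\pi/n)$, these reflections satisfy the braid relations. This is the usual unitary form of a composition factor of the Burau representation (see \cite{squier}).

The squares $\sigma_i^2$ are reflections with eigenvalue $\xi^2\neq1$. A subspace stable under $\sigma_i^2$ either contains $e_i$ or is orthogonal to it, so the pure braid group acts irreducibly. We obtain an irreducible unitary local system on the space of $n$ distinct complex numbers, with every hyperplane active.

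Now pull it back to the complement of the arrangement $\{z_i\pm z_j\,|\,i<j\}$ of type $D_n$, by the map $(z_i)\mapsto(z_i^2)$. This map is surjective on fundamental groups, because it has a section over the configurations in $\C\setminus(-\infty,0]$. It sends meridians to meridians. So the pull-back $\CalL$ is irreducible and unitary of rank $N$, and $a(\CalL)=N+2$. Thus (3) of Theorem \ref{sharpthm} is best possible, as is the real case of Corollary \ref{twocor}.
\end{example}

\begin{example}\label{tensorex}
External tensor products preserve irreducibility and unitarity. They multiply ranks and add the numbers $a(\CalL)$. Applied to Example \ref{sharpex}, they give real examples with $(N,a(\CalL))=(4,8)$, $(6,9)$ and $(8,12)$. So the hypothesis on $N$ cannot be dropped from (2) or (3) of Theorem \ref{sharpthm}.

Similarly, the fundamental group of the complement of three concurrent lines surjects onto $S_3$, with all meridians going to transpositions. The product of $s$ copies has rank $2s$ and a Galois covering of degree $6^s$. So the logarithmic growth in Corollary \ref{finitecor} is also correct.
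\end{example}

We do not know whether $N+3$ is attained in (2) of Theorem \ref{sharpthm}, nor whether that theorem remains true when logarithmic monodromy is allowed.

\end{document}
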